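\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Nb}{{\mathbb{N}}}
\newcommand{\Tb}{{\mathbb{T}}}
\newcommand{\Zb}{{\mathbb{Z}}}
\newcommand{\Cb}{{\mathbb{C}}}
\newcommand{\Vb}{{\mathbb{V}}}
\newcommand{\Wb}{{\mathbb{W}}}
\newcommand{\Gf}{\mathfrak G}
\newcommand{\Nf}{\mathfrak N}

\def\K{{\mathcal K}}
\def\O{{\mathcal O}}
\def\U{{\mathcal U}}
\def\PU{{\mathcal{PU}}}
\def\Ad{\operatorname{Ad}}
\def\id{\operatorname{id}}
\def\aut{\operatorname{Aut}}
\def\out{\operatorname{Out}}
\def\inn{\operatorname{Inn}}
\def\dist{\operatorname{dist}}
\def\spec{\operatorname{sp}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\epsilon}

\begin{document}

\title{On Reconstruction of Simple $C^*$-Algebras from Their Outer Automorphism Groups}
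\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a unital, separable, simple, infinite dimensional $C^*$-algebra can be reconstructed
from its outer automorphism group: every Borel isomorphism $\out(A)\to\out(B)$ is induced by a
unique Morita equivalence of $A$ with $B$ or with the opposite of $B$. Whether the word `Borel'
can be omitted is independent of ZFC, already for $A=B=\O_2$. In suitable Cohen extensions it can
be omitted for all such algebras, and under the Continuum Hypothesis for none.
\end{abstract}

\noindent {\bf MSC 2020}: 46L40, 46L05, 03E15, 03E35


\section{Introduction}

This paper is motivated by the question of how much a $C^*$-algebra and its outer automorphism
group know about each other. For the Cuntz algebras, the structure of $\out(\O_n)$ was investigated
by Conti, Hong and Szyma\'nski, \cite{CHS}, who exhibited large normal subgroups and showed that
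$\out(\O_2)$ is generated by elements of finite order. Very recently, Conti proved that
$\out(\O_n)$ is simple, \cite{Co}. As with any family of simple groups, one then wants to know
which of them are isomorphic and what their automorphisms are.

Reconstruction theorems are available for groups in which the unitaries of the algebra are visible.
The abstract unitary group is a complete invariant for several classifiable classes of
$C^*$-algebras, \cite{ABG}, and Aiello showed that the abstract group $\aut(\O_n)$ determines $n$,
\cite{Ai}. His proof begins by locating the inner automorphisms. In $\out(A)$ these have been
divided out, and since they do not form a closed subgroup, the quotient is not even Hausdorff.

We prove that, nevertheless, $\out(A)$ determines $A$ up to stable isomorphism or anti-isomorphism.
Let $A$ and $B$ be any unital, separable, simple, infinite dimensional $C^*$-algebras. No
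nuclearity or regularity is assumed. Then every isomorphism $\out(A)\to\out(B)$ with Borel graph is
induced by a unique Morita equivalence of $A$ with $B$ or $B^{\rm op}$, see Theorem \ref{main}
below. The same holds for the groups of approximately inner automorphisms modulo inner ones, which
thereby form a complete invariant, see Corollary \ref{complete}.

For abstract isomorphisms the answer depends on set theory. After more than continuum many Cohen
reals are added to a model of ZFC, every isomorphism $\out(A)\to\out(B)$ is Borel, and so comes from
a Morita equivalence, see Theorem \ref{cohen}. Under the Continuum Hypothesis, every $\out(A)$ has
automorphisms which are not Borel, see Theorem \ref{CH}. This parallels the theorems of Phillips and
Weaver, \cite{PW}, and Farah, \cite{Fa}, on automorphisms of the Calkin algebra. On the way we show,
in ZFC, that every countable subgroup of $\out(A)$ is its own double centralizer. The consequences
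for $\O_n$, and two questions which we leave open, are collected in Section 6.

The link between the group and the algebra is the central sequence algebra $F(A)$, known to be a
stable invariant, \cite{Kir}. In Section 3 we prove a converse: an isomorphism $F(A)\to F(B)$ which
acts by the same map in every coordinate comes from a Morita equivalence. In Section 4 we extract
such an isomorphism from a Borel isomorphism of the groups. Several ingredients have predecessors.
Central sequences were constructed from irreducible representations in \cite{AP,KOS,Kir,AK}, and
Lemma \ref{distance} is a version of Hadwin's asymptotic double commutant theorem, \cite{Ha}, in
which the commuting sequences lie in the algebra itself. The word length weights and the main step
of Theorem \ref{bicentralizer} appear for Kirchberg algebras in \cite[Proposition 3.5]{IM}. Borel
homomorphisms between quotients of Polish groups are studied systematically in \cite{BLP,Lu}.
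Finally, the passage from definability of an isomorphism to its regularity on generic points is in
the spirit of the work of Slaman and Woodin on the Turing degrees, \cite{Sl}.


\section{Notation and preliminaries}

Throughout, $A$ and $B$ are unital, separable, simple, infinite dimensional $C^*$-algebras. The group
$\aut(A)$ is Polish in the point-norm topology. We write $[\alpha]$ for the class of $\alpha$ in
$\out(A)$, and $\alpha\equiv\beta$ if $[\alpha]=[\beta]$. We denote by $\PU(A)$ the group
$\inn(A)=\U(A)/\Tb$ with the bi-invariant metric $d(\Ad u,\Ad v)=\min_{\mu\in\Tb}\|u-\mu v\|$. It
is a Polish group on which $\aut(A)$ acts continuously. Its inclusion in $\aut(A)$ is continuous,
and hence is a Borel isomorphism onto a Borel set. For descriptive set theory we refer to \cite{Ke}.

We fix closed subgroups $P\subseteq\aut(A)$ and $Q\subseteq\aut(B)$ containing all inner
automorphisms, and denote by $[P]$ and $[Q]$ their images in $\out(A)$ and $\out(B)$. The main
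examples are $P=\aut(A)$ and $P=\overline{\inn}(A)$.

Let $\overline B$ be the algebra $B$ with conjugate scalar multiplication. It is isomorphic to
$B^{\rm op}$ and has the same unitaries and automorphisms as $B$. By an {\em equivalence} from $A$
to $B$ we mean a $B$--$A$ or a $\overline B$--$A$ imprimitivity bimodule $X$. We write its inner
products as $\xi\eta^*$ and $\xi^*\eta$. Isomorphism classes of equivalences correspond to linear or
conjugate linear $*$-isomorphisms $A\otimes\K\to B\otimes\K$, modulo conjugation by multiplier
unitaries, \cite{BGR}. For $\alpha\in\aut(A)$ and $\beta\in\aut(B)$, let $X^{\beta,\alpha}$ be $X$
with actions $\beta(b)\xi\alpha(a)$ and inner products $\beta^{-1}(\xi\eta^*)$,
$\alpha^{-1}(\xi^*\eta)$.

\begin{definition}\rm
The {\em graph} of a group isomorphism $\Theta:[P]\to[Q]$ is the group
$$ \Gf=\{(\alpha,\beta)\in P\times Q : \Theta[\alpha]=[\beta]\}. $$
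We call $\Theta$ {\em Borel} if $\Gf$ is a Borel set. An equivalence $X$ {\em induces} $\Theta$ if
$X^{\beta,\alpha}\cong X$ for all $(\alpha,\beta)\in\Gf$, that is, if $\Theta$ is conjugation by the
corresponding stable isomorphism.
\end{definition}

Fix a free ultrafilter $\omega$ on $\Nb$. Let $A_\omega$ be the ultrapower and
$F(A)=A'\cap A_\omega$. The group $\out(A)$ acts on $F(A)$, and $F(A)^\Gamma$ denotes the fixed-point
algebra of $\Gamma\subseteq\aut(A)$. A state $\varphi$ of $A$ gives a state
$\varphi_\omega((x_n))=\lim_\omega\varphi(x_n)$ of $F(A)$. If $A\subseteq B(H)$ then
$A_\omega\subseteq B(H)_\omega$ acts isometrically on the Hilbert space ultrapower $H_\omega$.

Choose a dense sequence $(a_j)$ of self-adjoint contractions in $A$. For $x$ in any $C^*$-algebra
containing $A$ put $\nu(x)=\sup_j2^{-j}\|[x,a_j]\|$, and let
$$ C_\delta=\{x\in A : \|x\|\leq1,\ \nu(x)\leq\delta\}. $$
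On the unit ball, the condition $\nu(x)\leq\delta$ involves only finitely many commutators. Every
sequence with $x_n\in C_{1/n}$ represents an element of $F(A)$.

We use Glimm's lemma in the following form, \cite{BO}. If $D\subseteq B(H)$ is a separable unital
$C^*$-algebra, then each state of $D$ vanishing on $D\cap\K(H)$ is the limit of the vector states of
an orthonormal sequence. Note that $A\cap\K(H)=0$ in every representation of $A$.

The next two lemmas are essentially known. The first is Day's convexity argument.

\begin{lemma}\label{day}
Let $C\subseteq A$ be convex, and let $y\in A^{**}$ be in the weak$^*$ closure of $C$. Let
$T_1,\ldots,T_k:A\to A$ be continuous affine maps with $\|T_i^{**}y\|<c_i$. Then $y$ is in the
weak$^*$ closure of $\{x\in C:\|T_ix\|<c_i\text{ for all }i\}$.
\end{lemma}
{\em Proof.}
Let $O$ be a convex weak$^*$ neighbourhood of $y$. Choose weak$^*$ convergent nets $x_\lambda\to y$
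in $C\cap O$ and $b_{i,\lambda}\to T_i^{**}y$ in $A$, with $\|b_{i,\lambda}\|\leq\|T_i^{**}y\|$. Then
$(T_ix_\lambda-b_{i,\lambda})_i\to0$ weakly in $A^k$, so convex combinations of these tuples have
arbitrarily small norm.
\hfill$\Box$

\medskip
For a subgroup $\Gamma$ of $\aut(A)$, we call a pure state $\varphi$ {\em $\Gamma$-free} if
$\varphi\circ\gamma$ is inequivalent to $\varphi$ for every outer $\gamma\in\Gamma$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] $\|ax\|=\|a\|\,\|x\|$ for $a\in A$ and $x\in F(A)$.
\item[(b)] Let $\varphi,\psi$ be pure states. If $x=(x_n)\in F(A)$ then
$\lim_\omega x_n=\varphi_\omega(x)1$ weakly in the GNS representation of $\varphi$. We have
$\varphi_\omega=\psi_\omega$ if $\varphi$ and $\psi$ are equivalent, and
$\|\varphi_\omega-\psi_\omega\|=2$ otherwise.
\item[(c)] Every countable subgroup $\Gamma$ of $\aut(A)$ has a $\Gamma$-free pure state.
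\end{itemize}
\end{lemma}
{\em Proof.}
(a) The annihilator in $A$ of a non-zero element of $F(A)$ is a proper ideal, hence zero. Thus the
joint spectrum of $a^*a$ and $x^*x$ is the product of their spectra.

(b) The weak limit commutes with $A$, so it is a scalar. This also settles the equivalent case. In
the other case, apply Lemma \ref{day} to a central symmetry of $A^{**}$ on which $\varphi$ and $\psi$
take the values $1$ and $-1$.

(c) By \cite[Lemma 1.1]{Ki}, if $\gamma$ is outer, $u\in A$ and $D\neq0$ is a hereditary subalgebra,
then $\inf\|eu\gamma(e)\|=0$, where $e$ runs over the positive elements of $D$ of norm one. Enumerate
as $(\gamma_k,u_k)$ the pairs formed by an outer element of $\Gamma$ and a member of a countable dense
subset of $\U(A)$. Inductively choose positive $e_k\in D_k$ of norm one with
$\|e_ku_k\gamma_k(e_k)\|<1/2$, starting from $D_1=A$. After a small perturbation, $e_k$ acts as a
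unit on a non-zero hereditary subalgebra $D_{k+1}\subseteq D_k$. There is a pure state with
$\varphi(e_k)=1$ for all $k$. If $\varphi\circ\gamma^{-1}$ is equivalent to $\varphi$, Kadison's
transitivity theorem gives a unitary $u$ with $\|e_ku\gamma(e_k)\|=1$ for all $k$. This is impossible
for outer $\gamma\in\Gamma$.
\hfill$\Box$


\section{Central sequences and Morita equivalence}

In this section, $\varphi$ is a pure state of $A$, and $A$ acts on its GNS space $H$ with cyclic
vector $\Omega$. In the first two lemmas, $\Gamma$ is a countable subgroup of $\aut(A)$, possibly
trivial, for which $\varphi$ is $\Gamma$-free.

\begin{lemma}\label{transport}
If unit vectors $\xi,\eta\in H_\omega$ define the same state of $A$, then $x\xi=\eta$ for some
contraction $x\in F(A)^\Gamma$.
\end{lemma}
{\em Proof.}
Let $(\pi,L,\zeta)$ be the GNS triple of the common state, and let $V,W:L\to H_\omega$ be the
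intertwining isometries with $V\zeta=\xi$ and $W\zeta=\eta$. Let $p$ run through an approximate unit
of finite rank operators on $L$ which is quasicentral for $\pi(A)$. The contraction $y=WpV^*$ has
finite rank, so it is represented by a sequence of contractions $y_n\in B(H)$. Along the approximate
unit, $[y,a]=W[p,\pi(a)]V^*\to0$ for $a\in A$, and $\la y\xi,\eta\ra\to1$.

Fix $R\in\Nb$ and a finite symmetric set $\Sigma\subseteq\Gamma$. For $g$ in the group generated by
$[\Sigma]$, choose a representative $\gamma_g\in\Gamma$, with $\gamma_1=\id$, and put
$f(g)=\max(0,1-|g|/R)$, where $|g|$ is the word length. Write
$\sigma\gamma_g=\gamma_{[\sigma]g}\Ad w_{\sigma,g}$ for $\sigma\in\Sigma$. Identify $B(H)$ with a
central summand of $A^{**}$. Its images under the $\gamma_g$ are mutually orthogonal. Hence
$\tilde y_n=\sum_gf(g)\gamma_g(y_n)$ is a contraction in $A^{**}$ which acts on $H$ as $y_n$, and
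$$ \|[\tilde y_n,a]\|\leq\max_{|g|<R}\|[y_n,\gamma_g^{-1}(a)]\|, \qquad
\|\sigma(\tilde y_n)-\tilde y_n\|\leq \frac1R+\max_{|g|<R}\|[y_n,w_{\sigma,g}]\|. $$
Take $p$ far enough and apply Lemma \ref{day} to each $\tilde y_n$. We obtain a contraction
$x\in A_\omega$ for which $\nu(x)$, $|1-\la x\xi,\eta\ra|$ and $\|\sigma(x)-x\|$, $\sigma\in\Sigma$,
are at most $2/R$. A diagonal argument gives a contraction $x\in F(A)^\Gamma$ with
$\la x\xi,\eta\ra=1$.
\hfill$\Box$

\medskip
By separability, the left ideal $J=\{a:a\Omega=0\}$ is the closure of $A(1-e)$ for some positive
contraction $e\in A$. Put $K=\{\xi\in H_\omega:e\xi=\xi\}$. Since $\ker\varphi=J+J^*$, the unit
vectors of $K$ are exactly those which define the state $\varphi$.

\begin{lemma}\label{primitive}
\begin{itemize}
\item[(a)] The space $K$ is infinite dimensional, $F(A)$ acts on it faithfully, and $F(A)^\Gamma$ acts
on it irreducibly. In particular, $F(A)$ is primitive.
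\item[(b)] For all $\eps,\delta>0$ there is an $m$ such that $\dist(e^m\xi,C_\delta\Omega)<\eps$ for
every $\xi$ in the unit ball of $H$.
\end{itemize}
\end{lemma}
{\em Proof.}
(a) The shifts of an orthonormal sequence given by Glimm's lemma for $\varphi$ are orthonormal vectors
in $K$. Irreducibility follows from Lemma \ref{transport}. If $x\in F(A)$ then $\|xe^m\|=\|x\|$,
while $\|(1-e)e^m\|\leq1/m$. A diagonal argument gives $\eta$ in the unit ball of $K$ with
$\|x\eta\|=\|x\|$.

(b) If $\xi_m$ were a counterexample for each $m$, then $(e^m\xi_m)_m$ would lie in the unit ball of
$K$. By Lemma \ref{transport} it would equal $x\Omega$ for a contraction $x\in F(A)$, a contradiction.
\hfill$\Box$

\medskip
For $T\in B(H)$ put $\partial(T)=\sup\{\|[T,x]\|:x\in F(A),\ \|x\|\leq1\}$. We use the same notation
for rectangular matrices over $B(H)$, with $x$ acting diagonally.

\begin{lemma}\label{distance}
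We have $\dist(T,A)\leq3\partial(T)$. Likewise, a matrix $T$ is at distance at most $3\partial(T)$
from the matrices over $A$ of the same size.
\end{lemma}
{\em Proof.}
The second claim is the first one for $M_k(A)$, since $F(M_k(A))=1\otimes F(A)$. For the first, it
suffices to obtain the constant $3/2$ when $T=T^*$. If $\xi,\eta,x$ are as in Lemma \ref{transport},
then $x^*\eta=\xi$ and so
\begin{equation}\label{twovectors}
|\la T\eta,\eta\ra-\la T\xi,\xi\ra|=|\la[T,x]\xi,\eta\ra|\leq\partial(T).
\end{equation}
Let $D=C^*(A,T,\K(H))$, and call a state of $D$ singular if it vanishes on $\K(H)$. By Glimm's lemma,
singular states are given by vectors in $H_\omega$. Every state of $A$ has a singular extension.

Consider the states $\chi$ of $D$ for which there is a singular $\chi'$ with $\chi'|_A=\chi|_A$ and
$|\chi(T)-\chi'(T)|\leq\partial(T)$. They form a weak$^*$ closed convex set, which contains the vector
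states by (\ref{twovectors}). Hence it contains all states. Using (\ref{twovectors}) again, we see that
any two states which agree on $A$ differ on $T$ by at most $3\partial(T)$. A hermitian functional of
norm one vanishing on $A$ is half the difference of two such states, and the Hahn--Banach theorem
finishes the proof.
\hfill$\Box$

\medskip
We call a $*$-isomorphism $\Phi:F(A)\to F(B)$ {\em coordinatewise} if there is a map $\theta:A\to B$,
bounded on bounded sets, such that $(\theta(x_n))$ represents $\Phi(x)$ whenever $(x_n)$ represents
$x\in F(A)$. The map $\theta$ need not be linear or continuous.

For example, let $X$ be a $B$--$A$ imprimitivity bimodule. Choose $\xi_1,\ldots,\xi_k\in X$ with
$\sum\xi_i\xi_i^*=1$. Then $\theta(x)=\sum\xi_ix\xi_i^*$ gives a coordinatewise isomorphism $\Phi_X$,
characterized by
$$ \Phi_X(x)\xi=\xi x, \;\;\; x\in F(A),\ \xi\in X. $$
Our goal is to show that there are no other examples.

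Fix $\Phi$ and $\theta$ as in the definition. Symmetrizing and truncating $\theta$, we may assume that
$\theta(x^*)=\theta(x)^*$ and $\|\theta(x)\|\leq\|x\|$. Note that $\theta$ fixes scalars. For each
$*$-polynomial $p$,
\begin{equation}\label{uniform}
\|p(\theta(x_1),\ldots,\theta(x_k))\|-\|p(x_1,\ldots,x_k)\|\to0, \qquad
\|\theta(x_1x_2)-\theta(x_1)\theta(x_2)\|\to0
\end{equation}
as $\delta\to0$, uniformly in $x_i\in C_\delta$. Indeed, counterexamples chosen in $C_{1/n}$ would
represent elements of $F(A)$ on which $\Phi$ is not an isometric $*$-homomorphism.

\begin{lemma}\label{matching}
There is a pure state $\psi$ of $B$ with $\psi_\omega\circ\Phi=\varphi_\omega$.
\end{lemma}
{\em Proof.}
For a state $\chi$ of $B$ put
$D_\delta(\chi)=\sup\{|\chi(\theta(x))-\varphi(x)|:x=x^*\in C_\delta\}$.

Let $\eps>0$, $R=4/\eps$ and $\delta>0$. Choose a finite rank positive contraction
$q\in B(H)\subseteq A^{**}$ with $\nu(q)<\delta$ and $\varphi(q)>1-\delta$. By Lemma \ref{basic}(b),
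there is a $\delta'\in(0,\delta]$ such that $w=x-\varphi(x)$ satisfies $\|qwq\|\leq\eps$ for all
self-adjoint $x\in C_{\delta'}$. For a unit vector $\xi$ in the universal representation,
$$ |\la w\xi,\xi\ra|\leq\eps+4\|(1-q)\xi\|\leq2\eps+R\la(1-q)\xi,\xi\ra. $$
Thus $\pm w\leq2\eps+R(1-q)$. For $0\leq r\leq1$, an inequality $\pm w\leq c+Rr$ is the same as the
norm inequality $\|\pm w-Rr+R+2\|\leq c+R+2$. Therefore Lemma \ref{day} gives, for each finite set $E$
of self-adjoint elements of $C_{\delta'}$, a positive $r_E\in C_\delta$ with
$\varphi(r_E)\leq\delta$ and $\pm(x-\varphi(x))\leq3\eps+Rr_E$ for $x\in E$. If $\delta$ is small
enough in terms of $\eps$, then (\ref{uniform}) yields
\begin{equation}\label{dominate}
\pm(\theta(x)-\varphi(x))\leq4\eps+R\,\theta(r_E), \;\;\; x\in E,
\end{equation}
and also $\|1-\theta(r_E)\|\geq1-\eps/R$. Choose a state $\chi_E$ with
$\chi_E(\theta(r_E))\leq\eps/R$. A cluster point $\chi$ of the net $(\chi_E)$ satisfies
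$D_{\delta'}(\chi)\leq5\eps$. Hence $\inf_{\chi,\delta}D_\delta(\chi)=0$.

Now let $\eps$ be given again. Choose $\chi$ and a small $\delta$ with
$D_\delta(\chi)+\delta\leq\eps/R$, and repeat the construction of $\delta'$ and $r_E$. Then
$\chi(\theta(r_E))\leq\eps/R$ for all $E$. By Choquet's theorem, $\chi$ is the barycentre of a
probability measure $\mu$ on the pure states, and (\ref{dominate}) gives
$$ \int\max_{x\in E}|\psi(\theta(x))-\varphi(x)|\,d\mu(\psi)\leq5\eps. $$
As $B$ is separable, the supremum defining $D_{\delta'}$ may be taken over a fixed countable set. By
monotone convergence, some pure $\psi$ has $D_{\delta'}(\psi)\leq5\eps$, and so
$\|\psi_\omega\circ\Phi-\varphi_\omega\|\leq5\eps$. Finally, by Lemma \ref{basic}(b), the functionals
$\psi_\omega$ obtained for $\eps<1/5$ are all equal.
\hfill$\Box$

\medskip
Let $B$ act on the GNS space $H'$ of $\psi$, with cyclic vector $\Omega'$. As in (\ref{uniform}), for
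each $*$-polynomial $p$,
\begin{equation}\label{uniformstate}
\psi(p(\theta(x_1),\ldots,\theta(x_k)))-\varphi(p(x_1,\ldots,x_k))\to0
\end{equation}
as $\delta\to0$, uniformly in $x_i\in C_\delta$. This controls expressions of bounded length only. In
the next proof, auxiliary central sequences are used to pack arbitrarily long sums into such
expressions.

\begin{lemma}\label{linear}
For each $\eps>0$ there are $\delta>0$ and a linear contraction $T:H\to H'$ such that
$\|Tx\Omega-\theta(x)\Omega'\|\leq\eps$ for all $x\in C_\delta$.
\end{lemma}
{\em Proof.}
Let $x_1,\ldots,x_N\in C_\delta$, and let $t_i\geq0$ with $\sum t_i=1$. Take orthonormal
$\xi_1,\ldots,\xi_N\in K$. Kadison's transitivity theorem and functional calculus give mutually
orthogonal positive contractions $g_i\in F(A)$ with $g_i\xi_i=\xi_i$. Multiplying $g_i$ on the right by
a contraction which sends $\Omega$ to $\xi_i$, we obtain contractions $s_i\in F(A)$ with
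$$ s_i^*s_j=0 \;\; (i\neq j), \qquad s_i^*s_i\Omega=\Omega. $$
By Lemma \ref{matching}, the elements $s_i'=\Phi(s_i)$ satisfy the same relations with $\Omega'$.
For a contraction $m\in M_N(\Cb)$ define contractions
$$ \rho(m)=\sum_{i,j}m_{ij}s_is_j^*, \qquad v=\sum_i\sqrt{t_i}\,s_i, \qquad y=\sum_is_ix_is_i^*. $$
The first two lie in $F(A)$, and we denote their images under $\Phi$ by $\rho'(m)$ and $v'$. The third
lies in $A_\omega$ and satisfies $\nu(y)\leq\delta$. Represent it by a sequence $y_n\in C_{2\delta}$
and put $y'=(\theta(y_n))\in B_\omega$. Set
$$ \zeta=yv\Omega=\sum_i\sqrt{t_i}\,s_ix_i\Omega, \qquad
\zeta'=\sum_i\sqrt{t_i}\,s_i'\theta(x_i)\Omega'. $$
We have $ys_i\Omega=s_ix_i\Omega$, and $\rho(u)y\rho(u)v\Omega=yv\Omega$ for each diagonal matrix $u$
of signs. Apply (\ref{uniformstate}) to representing sequences in $C_{2\delta}$, for three fixed
polynomials. We get
\begin{align}
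\|y's_i'\Omega'-s_i'\theta(x_i)\Omega'\| & \leq\eta, \label{est1}\\
\|\rho'(u)y'\rho'(u)v'\Omega'-y'v'\Omega'\| & \leq\eta, \label{est2}\\
|\la\rho'(m)y'v'\Omega',y'v'\Omega'\ra-\la\rho(m)\zeta,\zeta\ra| & \leq\eta, \label{est3}
\end{align}
where $\eta$ depends only on $\delta$ and tends to $0$ with it.

Averaging (\ref{est2}) over $u$ shows that $y'v'\Omega'$ is within $\eta$ of
$\sum_i\sqrt{t_i}\,s_i's_i'^*y's_i'\Omega'$. The $s_i'$ have orthogonal ranges, so by (\ref{est1}) this
sum is within $\eta$ of $\zeta'$. Thus (\ref{est3}) gives
$$ \Big|\sum_{i,j}m_{ij}(G'_{ij}-G_{ij})\Big|=
|\la\rho'(m)\zeta',\zeta'\ra-\la\rho(m)\zeta,\zeta\ra|\leq5\eta, $$
where $G$ and $G'$ are the Gram matrices of the vectors $\sqrt{t_i}\,x_i\Omega$ and
$\sqrt{t_i}\,\theta(x_i)\Omega'$. Since $m$ is an arbitrary contraction, $\|G-G'\|_1\leq5\eta$ in the
trace norm.

The operators from $\Cb^N$ which send the standard basis to these two families have polar
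decompositions $WG^{1/2}$ and $W'G'^{1/2}$. For $T=W'W^*$, the Powers--St{\o}rmer inequality yields
$$ \sum_it_i\|Tx_i\Omega-\theta(x_i)\Omega'\|^2\leq\|G^{1/2}-G'^{1/2}\|_2^2\leq5\eta. $$
The left-hand side is affine in $(t_i)$. As a function of $T$, it is convex and lower semicontinuous
on the weakly compact unit ball of $B(H,H')$. By the minimax theorem, one contraction $T$ satisfies
$\|Tx_i\Omega-\theta(x_i)\Omega'\|^2\leq5\eta$ for all $i$. By compactness, one $T$ works for all of
$C_\delta$.
\hfill$\Box$

\medskip
For $S\in B(H,H')$ put $\partial(S)=\sup\{\|Sx-\Phi(x)S\|:x\in F(A),\ \|x\|\leq1\}$, and similarly for
adjoints and matrices of such operators. Together with the seminorms $\partial$ on $B(H)$ and $B(H')$,
these satisfy $\partial(S^*)=\partial(S)$ and
$\partial(ST)\leq\partial(S)\|T\|+\|S\|\partial(T)$.

\begin{lemma}\label{exact}
There is a non-zero $S\in B(H,H')$ with $\partial(S)=0$.
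\end{lemma}
{\em Proof.}
Let $\eps,\delta,T$ be as in Lemma \ref{linear}, with $\delta$ so small that
$\|\theta(zx)-\theta(z)\theta(x)\|\leq\eps$ on $C_\delta$. Take $m$ from Lemma \ref{primitive}(b) for
$\eps$ and $\delta/2$. Let $z\in C_{\delta/2}$, let $\xi\in H$ be a unit vector, and choose
$x\in C_{\delta/2}$ with $\|e^m\xi-x\Omega\|<\eps$. Consecutive terms of the list
$$ Tze^m\xi, \quad Tzx\Omega, \quad \theta(zx)\Omega', \quad \theta(z)\theta(x)\Omega', \quad
\theta(z)Tx\Omega, \quad \theta(z)Te^m\xi $$
differ by at most $\eps$. Hence $\partial(Te^m)\leq5\eps$, while $\|Te^m\Omega\|\geq1-\eps$. So for
each $\eta>0$ there is an $S'$ of norm one with $\partial(S')\leq\eta$.

We use $S'$, with $\eta$ small, to improve an arbitrary $S\in B(H,H')$. By Lemma \ref{distance}, there
is a self-adjoint $c\in A$ with $\|c-S'^*S'\|\leq7\eta$. Let $g\neq0$ be a positive function of $c$
supported in $[1-8\eta,\infty)$. By simplicity, $\sum_{i=1}^kr_i^*g^2r_i=1$ for some $r_i\in A$. The
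column $V=(S'gr_i)_i$ is a contraction with $\|V^*V-1\|\leq15\eta$ and $\partial(V)\leq\eta$. Applying
Lemma \ref{distance} to $B$ and the row $SV^*$, we find a row $b$ over $B$ with
$\|b-SV^*\|\leq3\partial(S)+4\eta\|S\|$. Then
$$ \|bV-S\|\leq3\partial(S)+19\eta\|S\|, \qquad \partial(bV)\leq\eta\|b\|. $$
Here $\eta$ is as small as we please. Start with $S_0$ of norm one and $\partial(S_0)<1/10$, and fix
$\eps_j>0$ with $\sum\eps_j<1/10$. We obtain operators $S_j$ with
$\|S_{j+1}-S_j\|\leq3\partial(S_j)+\eps_j$ and $\partial(S_{j+1})\leq\eps_j$. They converge in norm to
an $S$ with $\partial(S)=0$ and $\|S-S_0\|<1$.
\hfill$\Box$

\begin{theorem}\label{morita}
Every coordinatewise isomorphism $\Phi:F(A)\to F(B)$ equals $\Phi_X$ for a $B$--$A$ imprimitivity
bimodule $X$, unique up to isomorphism.
\end{theorem}
{\em Proof.}
The space $X=\{S\in B(H,H'):\partial(S)=0\}$ is a non-zero closed $B$--$A$ bimodule. By Lemma
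\ref{distance}, $X^*X\subseteq A$ and $XX^*\subseteq B$. These sets span non-zero ideals, so $X$ is an
imprimitivity bimodule, and $\Phi=\Phi_X$ by definition.

Suppose that also $\Phi=\Phi_Y$. The representation of $B$ on $Y\otimes_AH$ is irreducible, and
$\Phi(x)(\xi\otimes h)=\xi\otimes xh$ in its ultrapower. Hence its vector states $\chi$ satisfy
$\chi_\omega\circ\Phi=\varphi_\omega$. By Lemma \ref{basic}(b), we may identify $Y\otimes_AH$ with
$H'$. The operators $h\mapsto\xi\otimes h$ then embed $Y$ in $X$, preserving the actions and inner
products. Choose $\xi_i\in Y$ with $\sum\xi_i\xi_i^*=1$. Each $S\in X$ equals
$\sum\xi_i(\xi_i^*S)\in Y$.
\hfill$\Box$

\medskip
Since $\Phi_{X^{\beta,\alpha}}=\beta^{-1}\Phi_X\alpha$, it follows that
\begin{equation}\label{induces}
X^{\beta,\alpha}\cong X \;\Longleftrightarrow\; \Phi_X\circ\alpha=\beta\circ\Phi_X.
\end{equation}
Taking $X=A=B$ and $\beta=\id$, we recover the known fact that an automorphism acting trivially on
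$F(A)$ is inner, cf. \cite[Section 2]{IM}.


\section{Borel isomorphisms}

We begin with an elementary observation. Let $h,k$ be self-adjoint contractions with the same spectrum.
Then
\begin{equation}\label{scalars}
e^{ik}\in\Tb e^{ih} \;\Longrightarrow\; k=h,
\end{equation}
because no non-empty subset of an arc of length $2$ is invariant under a non-trivial rotation.

Call a sequence of unitaries $u_n\in A$ {\em rapid} if $\nu(w^*u_nw)<2^{-n}$ whenever $w$ is the product
of a subfamily of $u_{n-1},\ldots,u_1$, taken in this order. The empty product is allowed. Any
sufficiently central unitary extends a finite rapid sequence. For $S\subseteq\Nb$, let $u_{S,m}$ be the
product of the $u_n$ with $n\in S$, $n\leq m$, in decreasing order. Both $\Ad(u_{S,m})(a_j)$ and
$\Ad(u_{S,m}^*)(a_j)$ change by at most $2^{j-m}$ at step $m$. Thus
$$ u_S:=\lim_m\Ad(u_{S,m}) $$
exists in $P$ and depends continuously on $S\in2^\Nb$. If $(v_n)$ is also rapid and
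$\alpha\in\aut(A)$, then
\begin{equation}\label{summable}
\sum_{n\in S}\|\alpha(u_n)-v_n\|<\infty \;\Longrightarrow\; \alpha u_S\alpha^{-1}\equiv v_S,
\end{equation}
since the unitaries $v_{S,m}^*\alpha(u_{S,m})$ then converge in norm.

\begin{lemma}\label{sparse}
Let $\lambda\neq\id$ be a linear or conjugate linear $*$-automorphism of $F(A)$, given coordinatewise by
a map $\theta$. Put $\Delta(u,x)=\|\theta(uxu^*)-u\theta(x)u^*\|$.
\begin{itemize}
\item[(a)] There is an $\eps_0>0$ such that each $C_\delta$ contains a unitary $u$ and an element $x$
with $\Delta(u,x)>\eps_0$.
\item[(b)] Let $(u_n)$ be rapid and $S_0\subseteq\Nb$ infinite. If for each $n\in S_0$ there is an
$x_n\in C_{1/n}$ with $\Delta(u_n,x_n)>\eps_0$, then $\lambda$ fails to commute with $u_S$ for some
$S\subseteq S_0$.
\end{itemize}
\end{lemma}
{\em Proof.}
(a) Suppose that $\lambda(u)\in\Tb u$ for all unitaries $u\in F(A)$. If $\lambda$ is linear then
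$\lambda=\id$ by (\ref{scalars}). If it is conjugate linear then $\lambda(h)+h$ is a scalar for all
self-adjoint $h$. Comparing $\lambda(h^2)$ with $\lambda(h)^2$, we find that $h^2\in\Cb1+\Cb h$ for all
such $h$, contrary to Lemma \ref{primitive}. Thus some $u^*\lambda(u)$ is not a scalar. As $F(A)$ has
trivial centre, $\lambda(uxu^*)\neq u\lambda(x)u^*$ for some contraction $x$. Pass to representing
sequences.

(b) The sequences $(u_n)$, $(x_n)$ and $(\theta(x_n))$, $n\in S_0$, are central. Hence we may choose
$n_1<n_2<\cdots$ in $S_0$ so that, both for $y_k=x_{n_k}$ and for $y_k=\theta(x_{n_k})$,
$$ \|[y_k,u_{n_{k-1}}\cdots u_{n_1}]\|<2^{-k}, \qquad
\|[u_{n_k},u_{n_j}y_ju_{n_j}^*]\|<2^{-k} \;\; (j<k). $$
Let $S=\{n_k:k\in\Nb\}$, $u=(u_{n_k})_k$ and $x=(x_{n_k})_k$. In $F(A)$ we have $u_S(x)=uxu^*$ and
$u_S(\lambda(x))=u\lambda(x)u^*$, so $\|\lambda(u_S(x))-u_S(\lambda(x))\|\geq\eps_0$.
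\hfill$\Box$

\medskip
The following proposition recovers central sequences of unitaries from the outer group. It is closely
related to the Polishability of graphs of Borel homomorphisms, cf. \cite{Lu}, but we give a direct
proof. We write $\PU(F(A))=\U(F(A))/\Tb$, with the norm topology.

\begin{proposition}\label{germ}
Let $\Theta:[P]\to[Q]$ be a Borel isomorphism. There is a map $\theta_0:\PU(A)\to\PU(B)$ which, applied
coordinatewise, induces an isomorphism of topological groups $\Lambda:\PU(F(A))\to\PU(F(B))$ such that
$\Lambda\circ\alpha=\beta\circ\Lambda$ for all $(\alpha,\beta)\in\Gf$.
\end{proposition}
{\em Proof.}
Put $N=\PU(A)$ and $M=\PU(B)$, so that $N\times M$ is a normal subgroup of $\Gf$. Call a sequence in $N$
or $M$ {\em null} if it tends to $\id$ in the point-norm topology, and write $u_n\approx u_n'$ if
$d(u_n,u_n')\to0$.

{\em Step 1: two topologies on $\Gf$.}
Each section of $\Gf$ over $P$ is a coset of $M$, and so carries a $\sigma$-ideal of meagre sets.
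Meagreness can be tested using either some or every base point of the coset, so this assignment is
Borel on Borel. The uniformization theorem for large sections, \cite[18.6]{Ke}, gives a Borel lift
$f:P\to Q$ of $\Theta$. Let $\tau_A$ be the Polish topology on $\Gf$ transported from $M\times P$ by the
Borel isomorphism $(v,\alpha)\mapsto(\alpha,vf(\alpha))$. Define $\tau_B$ symmetrically, from
$N\times Q$ and a lift of $\Theta^{-1}$.

In the coordinates $M\times P$, a left or right translation of $\Gf$ is a Borel map which covers a
translation of $P$ and is a homeomorphism on each fibre. By the Kuratowski--Ulam theorem it preserves
$\tau_A$-meagre sets, and likewise for $\tau_B$. If $Z$ is a $\tau_B$-meagre Borel set, then
$\{(g,h):gh\in Z\}$ is $\tau_A\times\tau_B$-meagre. So some $Zh^{-1}$, and hence $Z$, is
$\tau_A$-meagre. By symmetry, the two topologies have the same meagre sets.

We will use the following fact. A Borel bijection of Polish spaces which preserves meagre sets in both
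directions restricts to a homeomorphism between comeagre Borel sets. The domain can be taken invariant
under any given countable group of such bijections.

{\em Step 2: a group of sequences.}
Let $\Nf$ be the set of sequences $(l_n)$ in $N\times M$ such that $l_ng\to g$ for a comeagre set of
$g\in\Gf$. The above fact, applied to the identity map, shows that $\tau_A$ and $\tau_B$ define the same
$\Nf$. Applied to a left translation, it shows that $\Nf$ is invariant under conjugation by $\Gf$.

Let $L$ be a countable subgroup of $N\times M$. Choose a comeagre Borel set
$E\subseteq(\Gf,\tau_A)^2$, invariant under left translations by $L\times L$, on which
$j(g,h)=(g,g^{-1}h)$ is a homeomorphism onto its image. For $(g,h)\in E$ and $l_n,l_n'\in L$ we have
\begin{itemize}
\item[(i)] if $l_ng\to g$, then $l_nh\to h$;
\item[(ii)] if $l_ng\to g$ and $l_n'h\to h$, then $l_n^{-1}l_n'h\to h$.
\end{itemize}
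Indeed, in (i) we have $j(l_ng,l_nh)=(l_ng,g^{-1}h)\to j(g,h)$. In (ii), $j(g,l_n^{-1}l_n'h)$ has the
same second coordinate as $j(l_ng,l_n'h)$, so it tends to $j(g,h)$. By (ii), $\Nf$ is a group.

{\em Step 3: $\Nf$ is the graph of an isomorphism.}
Put $c(u,\alpha)=f(u\alpha)f(\alpha)^{-1}\in M$ for $u\in N$. If $g$ has coordinates $(v,\alpha)$, then
$(u_n,v_n)g$ has coordinates $(v_nv\,c(u_n,\alpha)^{-1},u_n\alpha)$. Suppose that $\alpha$ lies in a
set, invariant under the $u_n$, on which $f$ is continuous. If $(u_n)$ is null then so is
$(c(u_n,\alpha))$, which therefore asymptotically commutes with $v$ in the metric $d$. Thus
\begin{equation}\label{description}
(u_n,v_n)g\to g\text{ in }\tau_A \;\Longleftrightarrow\;
(u_n)\text{ is null and }v_n\approx c(u_n,\alpha).
\end{equation}
By (\ref{description}) and its analogue for $\tau_B$, the members of $\Nf$ are pairs of null sequences,
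and membership depends only on their $\approx$-classes. Moreover, for $(u_n,v_n)\in\Nf$ we have
$u_n\approx1$ if and only if $v_n\approx1$.

Take $L=N_0\times M_0$, where $N_0$ and $M_0$ are countable dense subgroups of $N$ and $M$. Fix a point
$g$, with coordinates $(v,\alpha)$, such that the section $E_g$ is comeagre and $\alpha$ lies in an
$N_0$-invariant set on which $f$ is continuous. Put $\theta_0(u)=c(u,\alpha)$ for $u\in N_0$. Given a
null sequence $(u_n)$ in $N_0$, choose $v_n\in M_0$ with $v_n\approx\theta_0(u_n)$. Then
$(u_n,v_n)\in\Nf$ by (\ref{description}) and (i). For $u\notin N_0$ put $\theta_0(u)=\theta_0(u')$,
where $u'\in N_0$ and $d(u,u')$ is less than the distance from $u$ to $\id$ in a fixed metric on $P$.
Now $(u_n,\theta_0(u_n))\in\Nf$ for every null sequence in $N$. Symmetrically we obtain
$\theta_0':M\to N$.

It follows that $\theta_0$ and $\theta_0'$ induce mutually inverse, $\Gf$-equivariant homomorphisms of
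the groups of null sequences modulo $\approx$. Each of these properties holds for all null sequences,
so it is a statement about limits at $\id$ and holds for limits along $\omega$ as well. This defines
$\Lambda$. It is continuous since $d(\theta_0(u),1)\to0$ as $d(u,1)\to0$, and so is its inverse.
\hfill$\Box$

\medskip
To linearize $\Lambda$ we use a theorem of Bre\v{s}ar, \cite[Theorem 2]{Br}. Let $\ell$ be a linear
bijection between centrally closed prime unital complex algebras, neither of which satisfies the
standard polynomial identity $S_4$. If $[\ell(x^2),\ell(x)]=0$ for all $x$, then $\ell=c\Phi_0+p$, where
$c\neq0$ is a scalar, $\Phi_0$ is an isomorphism or anti-isomorphism, and $p$ is scalar valued. This
applies to $F(A)$ and $F(B)$. Indeed, prime $C^*$-algebras are centrally closed, \cite{Ara}, and by
Lemma \ref{primitive} our algebras are prime and have every matrix algebra as a subquotient.

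\begin{theorem}\label{main}
An isomorphism $\Theta:[P]\to[Q]$ is Borel if and only if it is induced by an equivalence from $A$ to
$B$. This equivalence is unique up to isomorphism. In particular, if $\out(A)$ and $\out(B)$ are Borel
isomorphic, then $A\otimes\K$ is isomorphic to $B\otimes\K$ or to $B^{\rm op}\otimes\K$.
\end{theorem}
{\em Proof.}
Let $\Theta$ be Borel, and take $\theta_0$ and $\Lambda$ from Proposition \ref{germ}. A continuous
homomorphism of Banach--Lie groups is smooth. The complexified differential of $\Lambda$ is a
$*$-preserving Lie isomorphism $F(A)/\Cb\to F(B)/\Cb$. Lift it to a linear bijection $\ell$ with
$\ell(1)=1$. Then $[\ell(x^2),\ell(x)]$ is a scalar, and so it is zero by the Wintner--Wielandt theorem.
Write $\ell=c\Phi_0+p$ as above. As $\ell$ preserves commutators modulo scalars, $c=1$ if $\Phi_0$ is an
isomorphism and $c=-1$ otherwise.

The maps $\Phi_0$ and $x\mapsto\Phi_0(x^*)^*$ agree modulo scalars and both preserve squares, so they are
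equal. Put $\Phi=\Phi_0$ if $c=1$, and $\Phi(x)=\Phi_0(x^*)$ if $c=-1$. In the latter case replace $B$ by
$\overline B$. Then $\Phi$ is a linear $*$-isomorphism with
$$ \Lambda(\Tb e^{ih})=\Tb\,\Phi(e^{ih}), \;\;\; h=h^*\in F(A). $$
By (\ref{scalars}) and the equivariance of $\Lambda$, we have $\Phi\circ\alpha=\beta\circ\Phi$ for all
$(\alpha,\beta)\in\Gf$.

We check that $\Phi$ is coordinatewise. Let $h\in A$ be a self-adjoint contraction. There is at most one
self-adjoint $k\in B$ whose spectrum has diameter less than $3$ and which satisfies
$\theta_0(\Ad e^{ih})=\Ad e^{ik}$ and $\max\spec k=\max\spec h$. Put $\theta(h)=k$ if it exists, and
$\theta(h)=0$ otherwise. Let $(h_n)$ and $(k_n)$ be sequences of self-adjoint contractions representing
$h\in F(A)$ and $\Phi(h)$. Then $\theta_0(\Ad e^{ih_n})=\Ad w_n$ with
$\lim_\omega\|w_n-e^{ik_n}\|=0$. Taking logarithms, we see that $(\theta(h_n))$ represents $\Phi(h)$ plus
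a scalar. The scalar is zero because $\spec\Phi(h)=\spec h$. So the map sending $0$ to $0$ and
$x\neq0$ to
$$ \|x\|\big(\theta(\operatorname{Re}x/\|x\|)+i\,\theta(\operatorname{Im}x/\|x\|)\big) $$
gives $\Phi$ coordinatewise. By Theorem \ref{morita} we have $\Phi=\Phi_X$, and $X$ induces $\Theta$ by
(\ref{induces}).

If $X$ and $Y$ both induce $\Theta$, then $\lambda=\Phi_Y^{-1}\Phi_X$ commutes with $P$. Lemma
\ref{sparse} forces $\lambda=\id$. Hence $X$ and $Y$ are bimodules over the same pair of algebras, and
$X\cong Y$ by Theorem \ref{morita}.

Finally, let $X$ induce $\Theta$, and let $\theta$ be a bounded linear map giving $\Phi_X$. Since
$\out(B)$ acts faithfully on $F(B)$, a pair $(\alpha,\beta)\in P\times Q$ lies in $\Gf$ if and only if
$\Phi_X\circ\alpha=\beta\circ\Phi_X$. This means that
$\sup_{x\in C_\delta}\|\theta(\alpha(x))-\beta(\theta(x))\|\to0$ as $\delta\to0$, which is a Borel
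condition.
\hfill$\Box$

\begin{corollary}\label{complete}
The groups $\overline{\inn}(A)/\inn(A)$ and $\overline{\inn}(B)/\inn(B)$ are Borel isomorphic if and
only if $A$ is stably isomorphic to $B$ or to $B^{\rm op}$.
\end{corollary}
{\em Proof.}
By Theorem \ref{main}, we only need to see that an imprimitivity bimodule $X$ induces an isomorphism of
these groups. Write $X=pA^k$ and $B=pM_k(A)p$. If $\alpha$ is approximately inner, then so is its
amplification $\alpha_k$, and $\Ad(w)\alpha_k$ fixes $p$ for some unitary $w\in M_k(A)$. Its restriction
$\beta$ to $B$ satisfies $X^{\beta,\alpha}\cong X$. Unitaries approximately implementing
$\Ad(w)\alpha_k$ asymptotically commute with $p$, so $\beta$ is approximately inner. By (\ref{induces}),
$[\alpha]\mapsto[\beta]$ is a homomorphism, and the dual bimodule gives its inverse.
\hfill$\Box$


\section{Abstract isomorphisms}

Both results on abstract isomorphisms rest on a study of centralizers. Let $T$ be a Cantor space or a
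countable discrete space, and let $c:T\to\aut(A)$ be continuous. Give $C(T,\PU(A))$ the topology of
uniform convergence on compact sets. The pairs $(k,y)$ with
$$ k(t)\,y=c_t\,y\,c_t^{-1}, \;\;\; t\in T, $$
form a closed subgroup of the Polish group $C(T,\PU(A))\rtimes\aut(A)$. Such a pair is determined by
$y$, and every inner $y$ occurs. Let $Y(c)$ be the closure of $\inn(A)$ in this subgroup. We regard
$Y(c)$ as a subgroup of $P$ with a finer Polish topology. Its image $[Y(c)]$ commutes with each $[c_t]$.
When $c$ is the inclusion of a countable subgroup $\Gamma$, we write $Y(\Gamma)$.

\begin{lemma}\label{pettis}
Let $z\in\aut(A)$, and suppose that $[z]$ commutes with $[y]$ for a non-meagre set of $y\in Y(c)$. Let
$x_n\in A$ be self-adjoint contractions such that $\nu(x_n)\to0$ and $c_t(x_n)-x_n\to0$ uniformly on
compact subsets of $T$. Then $z(x_n)-x_n\to0$.
\end{lemma}
{\em Proof.}
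The set of $y\in Y(c)$ with $zy\equiv yz$ is a non-meagre Borel subgroup, hence open and closed by
Pettis' theorem. It contains $\inn(A)$, so it is all of $Y(c)$. The map $y\mapsto(zyz^{-1}y^{-1},y)$ is a
Borel homomorphism from $Y(c)$ to $\PU(A)\rtimes\aut(A)$, and is therefore continuous. Since
$\Ad e^{ix_n}\to\id$ in $Y(c)$, we get $d(\Ad e^{iz(x_n)},\Ad e^{ix_n})\to0$. Now apply (\ref{scalars})
in $A_\omega$ to each subsequence.
\hfill$\Box$

\begin{theorem}\label{bicentralizer}
Every countable subgroup of $[P]$ equals its double centralizer in $[P]$. In particular, $[P]$ has
trivial centre.
\end{theorem}
{\em Proof.}
Let $\Gamma\subseteq P$ be a countable subgroup, and let $z\in P$ with $[z]\notin[\Gamma]$. Take a
$\la\Gamma,z\ra$-free pure state $\varphi$. The supremum of the central supports of the states
$\varphi\circ\gamma$, $\gamma\in\Gamma$, is a $\Gamma$-invariant central projection in $A^{**}$, on which
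$\varphi$ is $1$ and $\varphi\circ z$ is $0$. Lemma \ref{day} gives an asymptotically $\Gamma$-invariant
central sequence of positive contractions with $\varphi(x_n)\to1$ and $\varphi(z(x_n))\to0$. By Lemma
\ref{pettis}, $[z]$ does not centralize $[Y(\Gamma)]$.
\hfill$\Box$

\medskip
The proof of the next theorem follows the tree construction used for the Calkin algebra in \cite{PW,Fa}.

\begin{theorem}\label{CH}
Assume the Continuum Hypothesis. Then $[P]$ has $2^{\aleph_1}$ automorphisms, and so some of them are
not induced by equivalences.
\end{theorem}
{\em Proof.}
Let $\Gamma\subseteq P$ be a countable subgroup. By Lemmas \ref{basic}(c) and \ref{primitive},
$F(A)^\Gamma$ contains a non-scalar unitary. Thus the continuous injection $\PU(A)\to Y(\Gamma)$ is not a
homeomorphism. By the open mapping theorem, $Y(\Gamma)$ contains an outer automorphism.

Write $P=\{\alpha_\xi:\xi<\omega_1\}$. For each binary sequence $s$ of countable length we construct a
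countable subgroup $\Gamma_s\subseteq P$ and an element $y_s\in P$, so that
$$ \Gamma_s\subseteq\Gamma_t \;\text{ and }\; y_t\in y_sY(\Gamma_s)
\;\;\text{ whenever $t$ extends $s$.} $$
Start with the trivial group and $\id$. If $s$ has length $\xi$, take an outer $y\in Y(\Gamma_s)$ and a
$\gamma\in P$ with $y\gamma\not\equiv\gamma y$. Put $y_{s0}=y_s$ and $y_{s1}=y_sy$, and let $\Gamma_{si}$
be generated by $\Gamma_s$, $\gamma$, $\alpha_\xi$ and $y_{si}^{-1}\alpha_\xi y_{si}$.

If $s$ has limit length, take a cofinal sequence of initial segments $s_k$ and put
$\Gamma_s=\bigcup_k\Gamma_{s_k}$. The cosets $y_{s_k}Y(\Gamma_{s_k})$ form a decreasing sequence of Polish
spaces, and the inclusions are continuous with dense range. By the Mittag-Leffler theorem for complete
metric spaces they have a common point, which we take as $y_s$.

Conjugations by $[y_t]$ and $[y_s]$ agree on $[\Gamma_s]$ when $t$ extends $s$. So each branch of length
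$\omega_1$ defines an injective endomorphism of $[P]$, and its range contains every $[\alpha_\xi]$.
Different branches disagree on the element $[\gamma]$ chosen where they split. There are only $\aleph_1$
Borel sets, which gives the last claim.
\hfill$\Box$

\medskip
In the opposite direction, we show that the members of a generic Cantor family of automorphisms are
determined by commutation relations. Let $B(n,R)$ be the ball of radius $R$ in the free group on the set
$\{0,1\}^n$. We say that a continuous map $c:2^\Nb\to P$ {\em has towers} if for all $n,R\in\Nb$ and
$\eps>0$ there are mutually orthogonal positive elements $r_g\in A$ of norm one, $g\in B(n,R)$, such that
$$ \nu(r_g)<\eps, \qquad \|c_t(r_g)-r_{(t|n)g}\|<\eps $$
for all $t\in2^\Nb$, the latter whenever both indices lie in $B(n,R)$.

\begin{lemma}\label{towers}
The maps which have towers form a dense $G_\delta$ subset of the Polish group $C(2^\Nb,P)$.
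\end{lemma}
{\em Proof.}
For fixed $n,R,\eps$ the condition is open. It suffices to approximate a locally constant map $c$ by maps
satisfying it. Let $\Gamma$ be generated by the values of $c$, and let $D$ be the matrix algebra indexed
by $B(n,R)$. By Lemma \ref{primitive} and Kadison's transitivity theorem, $D$ is a quotient of a
subalgebra of $F(A)^\Gamma$. The cone $C_0((0,1],D)$ is projective, \cite{Lo}, so evaluation at $1$ lifts
to a $*$-homomorphism from the cone into $F(A)^\Gamma$.

Let $r_g$ be the image of $f\otimes e_{gg}$, where $0\leq f\leq1$ is supported in $[1/2,1]$ and $f(1)=1$.
For $\tau\in\{0,1\}^n$, extend the partial map $g\mapsto\tau g$ to a permutation of $B(n,R)$. A unitary
path equal to $1$ at $0$ and to this permutation matrix on $[1/2,1]$ gives a unitary $u_\tau\in F(A)$
with $u_\tau r_gu_\tau^*=r_{\tau g}$ whenever both indices lie in $B(n,R)$. Lift the $u_\tau$ to
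unitaries $u_{\tau,k}$, and the $r_g$ to mutually orthogonal positive elements of norm one. The maps
$t\mapsto\Ad(u_{t|n,k})c_t$ converge to $c$ along $\omega$, and satisfy the condition for
$\omega$-almost all $k$.
\hfill$\Box$

\medskip
For a finite binary word $\sigma$ put $\gamma_\sigma=c_{\sigma000\ldots}$, and let $c^\sigma$ be the map
$t\mapsto\gamma_\sigma^{-1}c_t$ on the set of sequences $t$ which begin with $\sigma$.

\begin{lemma}\label{linking}
Let $c$ have towers, and let $s\in2^\Nb$ and $z\in\aut(A)$. Suppose that the hypothesis on $z$ and $c$ in
Lemma \ref{pettis} holds for the pair $(z,c)$, and also for $(\gamma_\sigma^{-1}z,c^\sigma)$ whenever
$\sigma$ is an initial segment of $s$. Then $z\equiv c_s$.
\end{lemma}
{\em Proof.}
Let $0<\eps<1$. By Lemma \ref{pettis} there is a $\delta\in(0,\eps]$ such that
\begin{equation}\label{invariant}
y=y^*\in C_\delta,\ \ \sup_t\|c_t(y)-y\|\leq\delta \;\Longrightarrow\; \|z(y)-y\|\leq\eps.
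\end{equation}
Fix an integer $R\geq4/\delta$. The products of at most $R$ factors $c_t^{\pm1}$ form a compact subset
$W$ of $\aut(A)$. Hence there is a $\delta'>0$ with $w(C_{\delta'})\subseteq C_{\delta/2}$ for all
$w\in W$. Let $x\in C_{\delta'}$ be self-adjoint. We will show that $\|z(x)-c_s(x)\|\leq2\eps$. It then
follows that $z$ and $c_s$ agree on $F(A)$, and so $z\equiv c_s$.

By compactness, there is an $n$ such that $\|c_t(w(x))-\gamma_{t|n}(w(x))\|\leq\delta/4$ for all $t$ and
all $w\in W$. Extend $\tau\mapsto\gamma_\tau$, $\tau\in\{0,1\}^n$, to a homomorphism $g\mapsto\gamma_g$ of
the free group. Take towers $(r_{g,k})_g$ for the parameters $n,R,1/k$, and let
$r_g=(r_{g,k})_k\in F(A)$. With $f(g)=\max(0,1-|g|/R)$, define self-adjoint contractions
$$ y_k=\sum_{|g|<R}f(g)\,r_{g,k}^{1/2}\,\gamma_g(x)\,r_{g,k}^{1/2}. $$
By orthogonality, $\limsup_k\nu(y_k)\leq\delta/2$. As $k\to\infty$, the distance from $c_t(y_k)$ to
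$$ \sum_{|g|<R}f(g)\,r_{\tau g,k}^{1/2}\,c_t(\gamma_g(x))\,r_{\tau g,k}^{1/2}, \qquad \tau=t|n, $$
tends to zero uniformly in $t$. This sum is within $\delta/4+1/R\leq\delta/2$ of $y_k$. Thus
(\ref{invariant}) applies to $y_k$ for large $k$, and $y=(y_k)=\sum_gf(g)\gamma_g(x)r_g\in A_\omega$
satisfies $\|z(y)-y\|\leq\eps$.

Let $\sigma=s|n$ and $|g|<R$. The sequence $(r_{g,k})_k$ is asymptotically invariant under $c^\sigma_t$,
uniformly in $t$. Lemma \ref{pettis} gives $z(r_g)=\gamma_\sigma(r_g)=r_{\sigma g}$. Consequently
$$ (z(y)-y)\,r_\sigma=\big(z(x)-f(\sigma)\gamma_\sigma(x)\big)\,r_\sigma^2. $$
By Lemma \ref{basic}(a), $\|z(x)-f(\sigma)\gamma_\sigma(x)\|\leq\eps$. Hence
$\|z(x)-c_s(x)\|\leq\eps+1/R+\delta/4\leq2\eps$.
\hfill$\Box$

\medskip
We recall some standard facts on Cohen forcing, \cite{BJ,Je}. Let $\kappa$ be an uncountable cardinal. A
{\em $\kappa$-Cohen extension} of a model $\Wb$ of ZFC is a generic extension by the poset of finite
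partial functions from $\kappa$ to $\{0,1\}$. Separable $C^*$-algebras, Polish spaces and Borel maps
coded in $\Wb$ are reinterpreted in the extension, the first two by completion.
\begin{itemize}
\item[(C1)] The poset is homogeneous and satisfies the countable chain condition. Each real in the
extension has a name involving only countably many coordinates.
\item[(C2)] In a non-empty Polish space coded in $\Wb$, the points of $\Wb$ form a non-meagre set in the
extension.
\item[(C3)] For each real $r$ in the extension, the extension is also a $\kappa$-Cohen extension of
$\Wb[r]$.
\end{itemize}

\begin{proposition}\label{base}
Work in a $\kappa$-Cohen extension of a model $\Wb$ in which $A$ and $P$ are coded. If an automorphism
$\Psi$ of the group $[P]$ fixes $[\alpha]$ for all $\alpha\in P\cap\Wb$, then $\Psi=\id$.
\end{proposition}
{\em Proof.}
Let $c\in C(2^\Nb,P)$ be coded in $\Wb$ and have towers. Let $s\in2^\Nb$ be arbitrary and
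$[z]=\Psi[c_s]$. If $y\in Y(c)\cap\Wb$, then $[y]$ commutes with $[c_s]$ and is fixed by $\Psi$, so it
commutes with $[z]$. By (C2) these $y$ form a non-meagre set. As $\gamma_\sigma\in\Wb$, the same argument
applies to $\gamma_\sigma^{-1}z$ and $c^\sigma$ for each initial segment $\sigma$ of $s$. Lemma
\ref{linking} yields $\Psi[c_s]=[c_s]$.

If $b\in C(2^\Nb,P)$ is any map coded in $\Wb$, then by Lemma \ref{towers} there is a $c$ coded in $\Wb$
such that both $c$ and $bc$ have towers. Hence
\begin{equation}\label{oldcompact}
\Psi[b_s]=[b_s], \;\;\; s\in2^\Nb.
\end{equation}

Now let $\alpha\in P$ and $[z]=[\alpha]^{-1}\Psi[\alpha]$, and suppose that $z$ is outer. Take $\Delta$
and $\eps_0$ from Lemma \ref{sparse} for $\theta=z$. Let $U_0\in\Wb$ be a countable dense subgroup of
$\U(A)$, with the discrete topology. The pairs of rapid sequences $(u_n)$, $(v_n)$ in $U_0$ form a closed
subset of $(U_0\times U_0)^\Nb$ coded in $\Wb$. Call an index $n$ good for such a pair if
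$$ \|\alpha(u_n)-v_n\|<2^{-n} \;\;\text{ and }\;\; \Delta(u_n,x)>\eps_0\text{ for some }x\in C_{1/n}. $$
By Lemma \ref{sparse}(a), any finite initial segment can be extended so that the next index is good. So
the pairs with infinitely many good indices form a dense $G_\delta$ set, and by (C2) one of them belongs to
$\Wb$. Let $S_0$ be its set of good indices.

For $S\subseteq S_0$ we have $\alpha u_S\alpha^{-1}\equiv v_S$ by (\ref{summable}), and $\Psi$ fixes
$[u_S]$ and $[v_S]$ by (\ref{oldcompact}). Therefore $[z]$ commutes with $[u_S]$ for every
$S\subseteq S_0$. This contradicts Lemma \ref{sparse}(b).
\hfill$\Box$

\begin{theorem}\label{cohen}
Let $\Vb$ be a model of ZFC, and let $\kappa>2^{\aleph_0}$ in $\Vb$. In a $\kappa$-Cohen extension
$\Vb[G]$ the following holds for all $A$, $B$, $P$ and $Q$. Every isomorphism of abstract groups
$\Theta:[P]\to[Q]$ is Borel, and hence is induced by a unique equivalence from $A$ to $B$.
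\end{theorem}
{\em Proof.}
Let $f:P\to Q$ be any lift of $\Theta$, regarded as a function on real codes, and fix a name for it. In
$\Vb$, a set of at most $2^{\aleph_0}$ coordinates supports at most $2^{\aleph_0}$ nice names for reals.
Assign to each nice name a nice name for its image under $f$, and close off in $\omega_1$ steps. We obtain
a set $I\subseteq\kappa$, of size at most $2^{\aleph_0}$ in $\Vb$, such that $\Wb=\Vb[G|I]$ contains codes
for $A,B,P,Q$ and also the restriction $f_0$ of $f$ to $P\cap\Wb$. Note that $\Vb[G]$ is a $\kappa$-Cohen
extension of $\Wb$.

By Proposition \ref{base}, $\Theta$ is the only isomorphism with $\Theta[\alpha]=[f_0(\alpha)]$ on the
domain of $f_0$. This defines $\Theta$ and $\Gf$ from parameters in $\Wb$. By homogeneity, it is forced
over $\Wb$ that exactly one such isomorphism exists.

The forcing is equivalent to first adding a Cohen generic point $x$ of $P$ and then $\kappa$ Cohen reals.
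A name for a representative of $\Theta[x]$ involves only $x$ and countably many further coordinates, which
we combine into one Cohen real $r$. So there is a Borel map $h:P\times2^\Nb\to Q$ coded in $\Wb$ such that
$(x,h(x,r))\in\Gf$ is forced. By (C3), in $\Vb[G]$ we have
$$ \Theta[x]=[h(x,r)] \;\;\text{ for every $(x,r)$ which is Cohen generic over $\Wb$.} $$
For $(\alpha,\beta)\in P\times Q$ consider the Borel set
$$ Z_{\alpha,\beta}=\{(x,r,r')\in P\times2^\Nb\times2^\Nb : h(\alpha x,r')\equiv\beta\,h(x,r)\}, $$
which is coded in $\Wb[\alpha,\beta]$. By (C3), every non-empty open set contains a triple generic over
$\Wb[\alpha,\beta]$. For such a triple, both $(x,r)$ and $(\alpha x,r')$ are generic over $\Wb$, so the
triple lies in $Z_{\alpha,\beta}$ if and only if $\Theta[\alpha]=[\beta]$. Hence $(\alpha,\beta)\in\Gf$ if
and only if $Z_{\alpha,\beta}$ is comeagre. This is a Borel condition by the Montgomery--Novikov theorem,
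\cite[16.1]{Ke}. Now apply Theorem \ref{main}.
\hfill$\Box$


\section{The outer automorphism group of $\O_n$}

We return to the Cuntz algebras $\O_n$, $2\leq n\leq\infty$. Recall that $K_0(\O_n)$ is $\Zb/(n-1)$ for
finite $n$ and $\Zb$ for $n=\infty$, and is generated by the class of the unit, \cite{Cu}.

\begin{corollary}\label{cuntz}
The groups $\out(\O_n)$ and $\out(\O_m)$ are Borel isomorphic only if $n=m$. The group of Borel
automorphisms of $\out(\O_n)$, modulo the inner ones, is isomorphic to
$$ (\Zb/(n-1))^\times\times\Zb/2 \;\;\text{ if } n<\infty, \qquad
\Zb/2\times\Zb/2 \;\;\text{ if } n=\infty. $$
In the models of Theorem \ref{cohen}, both statements hold for abstract isomorphisms.
\end{corollary}
{\em Proof.}
An equivalence induces an isomorphism of $K_0$-groups, which gives the first claim. Let $E$ be the group
of isomorphism classes of equivalences from $\O_n$ to itself. Recording the action on $K_0$, and whether
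the corresponding stable automorphism is linear, we get a homomorphism
$$ E\to\aut(K_0(\O_n))\times\Zb/2. $$
It is surjective. Indeed, every automorphism of $K_0(\O_n)$ lifts to $\O_n\otimes\K$ by the
Kirchberg--Phillips theorem, \cite{Ro}, and there is a conjugate linear automorphism of $\O_n$ fixing the
generating isometries. Non-zero projections in $\O_n\otimes\K$ with the same $K_0$-class are equivalent,
\cite{Cu}. Hence a bimodule in the kernel is isomorphic to $\O_n$ as a right Hilbert module, and so comes
from an automorphism. Thus the kernel is $\out(\O_n)$. By Theorem \ref{main}, the conjugation action on
this normal subgroup identifies $E$ with the group of Borel automorphisms of $\out(\O_n)$.
\hfill$\Box$

\medskip
Together with Theorem \ref{CH}, this has the following consequence.

\begin{corollary}
If ZFC is consistent, then it neither proves nor refutes that every automorphism of the group
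$\out(\O_2)$ is inner up to complex conjugation.
\end{corollary}

We end with two questions. The automorphisms constructed in Theorem \ref{CH} do not distinguish between
algebras, and we have not decided whether the mere existence of an abstract isomorphism
$\out(A)\cong\out(B)$ implies, in ZFC alone, that $A$ is stably isomorphic to $B$ or $B^{\rm op}$. Is this
the case? And does the conclusion of Theorem \ref{cohen} follow from the Open Colouring Axiom, as its
analogue for the Calkin algebra does?


\begin{thebibliography}{99}

\bibitem{Ai} V. Aiello, {\em The abstract automorphism group of the Cuntz algebra $\O_n$ remembers $n$},
arXiv:2612.00200.

\bibitem{AP} C. A. Akemann and G. K. Pedersen, {\em Central sequences and inner derivations of separable
$C^*$-algebras}, Amer. J. Math. {\bf 101} (1979), 1047--1061.

\bibitem{ABG} A. Al-Rawashdeh, A. Booth and T. Giordano, {\em Unitary groups as a complete invariant},
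J. Funct. Anal. {\bf 262} (2012), 4711--4730.

\bibitem{AK} H. Ando and E. Kirchberg, {\em Non-commutativity of the central sequence algebra for
separable non-type I $C^*$-algebras}, J. London Math. Soc. {\bf 94} (2016), 280--294.

\bibitem{Ara} P. Ara, {\em The extended centroid of $C^*$-algebras}, Arch. Math. {\bf 54} (1990),
358--364.

\bibitem{BJ} T. Bartoszy\'nski and H. Judah, {\em Set theory. On the structure of the real line},
A K Peters, 1995.

\bibitem{BLP} J. Bergfalk, M. Lupini and A. Panagiotopoulos, {\em The definable content of homological
invariants I: ${\rm Ext}$ \& $\lim^1$}, arXiv:2008.08782.

\bibitem{Br} M. Bre\v{s}ar, {\em Commuting traces of biadditive mappings, commutativity-preserving
mappings and Lie mappings}, Trans. Amer. Math. Soc. {\bf 335} (1993), 525--546.

\bibitem{BGR} L. G. Brown, P. Green and M. A. Rieffel, {\em Stable isomorphism and strong Morita
equivalence of $C^*$-algebras}, Pacific J. Math. {\bf 71} (1977), 349--363.

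\bibitem{BO} N. P. Brown and N. Ozawa, {\em $C^*$-algebras and finite-dimensional approximations},
Amer. Math. Soc., 2008.

\bibitem{Co} R. Conti, {\em Simplicity of $\out(\O_n)$}, arXiv:2612.25391.

\bibitem{CHS} R. Conti, J. H. Hong and W. Szyma\'nski, {\em On conjugacy of maximal abelian subalgebras
and the outer automorphism group of the Cuntz algebra}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 145}
(2015), 269--279; arXiv:1308.3840.

\bibitem{Cu} J. Cuntz, {\em $K$-theory for certain $C^*$-algebras}, Ann. of Math. {\bf 113} (1981),
181--197.

\bibitem{Fa} I. Farah, {\em All automorphisms of the Calkin algebra are inner}, Ann. of Math. {\bf 173}
(2011), 619--661.

\bibitem{Ha} D. W. Hadwin, {\em An asymptotic double commutant theorem for $C^*$-algebras},
Trans. Amer. Math. Soc. {\bf 244} (1978), 273--297.

\bibitem{IM} M. Izumi and H. Matui, {\em $\Zb^2$-actions on Kirchberg algebras}, Adv. Math. {\bf 224}
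(2010), 355--400.

\bibitem{Je} T. Jech, {\em Set theory}, third edition, Springer, 2003.

\bibitem{Ke} A. S. Kechris, {\em Classical descriptive set theory}, Springer, 1995.

\bibitem{Kir} E. Kirchberg, {\em Central sequences in $C^*$-algebras and strongly purely infinite
algebras}, in Operator Algebras: The Abel Symposium 2004, 175--231, Springer, 2006.

\bibitem{Ki} A. Kishimoto, {\em Outer automorphisms and reduced crossed products of simple
$C^*$-algebras}, Commun. Math. Phys. {\bf 81} (1981), 429--435.

\bibitem{KOS} A. Kishimoto, N. Ozawa and S. Sakai, {\em Homogeneity of the pure state space of a
separable $C^*$-algebra}, Canad. Math. Bull. {\bf 46} (2003), 365--372.

\bibitem{Lo} T. A. Loring, {\em Lifting solutions to perturbing problems in $C^*$-algebras},
Amer. Math. Soc., 1997.

\bibitem{Lu} M. Lupini, {\em The exact completion of the category of Polish groups}, arXiv:2608.13693.

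\bibitem{PW} N. C. Phillips and N. Weaver, {\em The Calkin algebra has outer automorphisms},
Duke Math. J. {\bf 139} (2007), 185--202.

\bibitem{Ro} M. R{\o}rdam, {\em Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math.
Sci. {\bf 126}, Springer, 2002.

\bibitem{Sl} T. A. Slaman, {\em Global properties of the Turing degrees and the Turing jump}, in
Computational prospects of infinity, Part I, World Scientific, 2008.

\end{thebibliography}

\end{document}
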